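# Free boundary regularity in the two-phase Alt–Phillips problem, and the threshold γ = 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sign-changing minimizers of $\int \frac12|\nabla u|^2+\lambda_+(u^+)^\gamma+\lambda_-(u^-)^\gamma$. For $0<\gamma<1$ we prove, in every dimension $n$, that both free boundaries are $C^1$ hypersurfaces outside a closed set of dimension at most $n-3$. This was known only for $n=2$. For all $0<\gamma<2$ we also estimate the modulus of continuity of the normal near flat branch points. It is Hölder if $\gamma<2/3$, of the form $\exp(-c\sqrt{|\log r|})$ if $\gamma=2/3$, and $|\log r|^{-(2-\gamma)/(3\gamma-2)}$ if $\gamma>2/3$. The last two rates are optimal. In particular, the sharp modulus for the two-phase obstacle problem is $1/|\log r|$.

## 1. Introduction

Fix $n\ge2$, $\gamma\in(0,2)$ and $\lambda_\pm>0$, and set
$$J(u,D)=\int_D \tfrac12|\nabla u|^2+W(u),\qquad W(t)=\lambda_+(t^+)^\gamma+\lambda_-(t^-)^\gamma .$$
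A *minimizer* in $\Omega$ is a function $u\in H^1_{\rm loc}(\Omega)$, of any sign, that minimizes $J$ under compactly supported perturbations. Its free boundaries are $\Gamma^\pm=\Omega\cap\partial\{\pm u>0\}$. The difficulty specific to the two-phase problem lies at *branch points*, the points of $\Gamma^+\cap\Gamma^-$ where $\nabla u=0$. There the two free boundaries may separate.

### Previous results

- For $\gamma=1$, the two-phase obstacle problem, Shahgholian, Uraltseva and Weiss [SUW] proved that $\Gamma^\pm$ are $C^1$ graphs near branch points, and in general not $C^{1,\rm Dini}$.
- For $1<\gamma<2$, Fotouhi and Shahgholian [FS] proved that $\Gamma^\pm$ are $C^1$ when $u$ is close to a one-dimensional solution.
- For the non-convex range $0<\gamma<1$, Lindgren and Petrosyan [LP] proved $C^1$ regularity when $n=2$. For $n\ge3$, to our knowledge, no regularity at branch points was known. Alamri and Urbano [AU] recently showed that $(\Gamma^+\cup\Gamma^-)\cap\{\nabla u=0\}$ has locally finite $\mathcal H^{n-1+\gamma/(2-\gamma)}$ measure.
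- In the limiting Bernoulli case $\gamma=0$, De Philippis, Spolaor and Velichkov [DSV] proved $C^{1,\alpha}$ regularity near two-phase points.

For the one-phase theory see [AP, DS1, SY1, FR].

### New results

Let
$$\beta=\frac2{2-\gamma},\qquad s=\beta\gamma=2\beta-2,\qquad U(t)=c_+(t^+)^\beta-c_-(t^-)^\beta,$$
where $c_\pm>0$ are determined by $U'=\sqrt{2W(U)}$. The *flat solutions* are $U(x\cdot e)$, $\max\{U(x\cdot e),0\}$ and $\min\{U(x\cdot e),0\}$, with $|e|=1$. Constants depending only on $n,\gamma,\lambda_\pm$ are called universal. We write $x=(x',x_n)$, and $B'_r$ for balls in $\mathbb R^{n-1}$. For $\alpha>0$ and $0<r\le1$ put
$$\omega_\alpha(r)=\begin{cases} r^\alpha, & 0<\gamma<2/3,\\ \exp\big(-\alpha\sqrt{\log(2/r)}\big), & \gamma=2/3,\\ \big(\log(2/r)\big)^{-\frac{2-\gamma}{3\gamma-2}}, & 2/3<\gamma<2.\end{cases}$$

**Theorem 1.** *Let $0<\gamma<2$. There are universal $\varepsilon_0,\alpha,C>0$ with the following property. If $u$ is a minimizer in $B_2$ and $|u-U(x_n)|\le\varepsilon_0$, then in $B_{1/2}$*
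$$\{u>0\}=\{x_n>g^+(x')\},\qquad \{u<0\}=\{x_n<g^-(x')\},$$
*where $g^-\le g^+$ are $C^1$ functions on $B'_{1/2}$ and*
$$|\nabla g^\pm(x')-\nabla g^\pm(y')|\le C\,\omega_\alpha(|x'-y'|).$$
*If instead $u$ is $\varepsilon_0$-close to $\max\{U(x_n),0\}$ or to $\min\{U(x_n),0\}$, then one phase is absent in $B_{1/2}$ and the conclusion holds for the other.*

**Theorem 2.** *Let $0<\gamma<1$ and let $u$ be a minimizer in $\Omega\subset\mathbb R^n$. There is a relatively closed set $\Sigma$ such that $\Gamma^+\setminus\Sigma$ and $\Gamma^-\setminus\Sigma$ are $C^1$ hypersurfaces whose normals locally have modulus of continuity $C\omega_\alpha$. The set $\Sigma$ is empty if $n=2$, discrete if $n=3$, and has Hausdorff dimension at most $n-3$ if $n\geq 4$.*

**Theorem 3.** *Let $2/3\le\gamma<2$. For all $n$ and $\lambda_\pm$ there are a minimizer as in Theorem 1, with a branch point at $0$, and constants $c,\alpha'>0$ such that*
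$$g^+(-re_1)-g^-(-re_1)\ge c\,r\,\omega_{\alpha'}(r)\qquad\text{for all small } r>0 .$$

The two graphs are tangent at $0$. Hence, for $\gamma\ge2/3$, Theorem 3 shows that the modulus in Theorem 1 is optimal up to the values of the constants. So flat two-phase free boundaries are always $C^{1,\alpha}$ exactly when $\gamma<2/3$, and always $C^{1,\rm Dini}$ exactly when $\gamma<1$. To our knowledge these rates are new even for $n=2$, and even for $\gamma=1$. Savin and Yu [SY2] found a logarithmic rate in the related triple membrane problem.

The bound $n-3$ in Theorem 2 is optimal for $\gamma$ close to $1$, since the radial cone in $\mathbb R^3$ is then minimizing [SY1]. We do not determine the best Hölder exponent for $\gamma<2/3$, nor whether $\Sigma$ can contain branch points.

### The method

The guiding idea comes from De Silva and Savin's work on negative powers [DS2]. The function $w=U^{-1}(u)$ satisfies
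$$\Delta w=\frac s2\,\frac{1-|\nabla w|^2}{w}\quad\text{in }\{u\ne0\},\tag{1.1}$$
and the linearization at $w=x_n$ is $\mathcal L_0=\Delta+\frac{s}{x_n}\partial_n$. In one dimension, the first integral $\mu=u'^2-2W(u)$ is proportional to the coefficient of the singular solution $\int t^{-s}dt$ of $\mathcal L_0$ in the expansion of $w$. In [DS2] the free boundary condition is identified as $\mu=0$. It is exploited through calibrations and through barriers built on that singular solution.

With two phases the condition becomes $\mu\ge0$, and $\mu$ is the contact force between the phases. If the level sets have slope at most $\ell$, barriers built on $\int t^{-s}dt$ show that the phases are coupled with strength
$$\kappa(\ell)=\Big(\int_\ell^1t^{-s}\,dt\Big)^{-1}.$$
The slope therefore improves by a factor $1-c\kappa(\ell)$ from one scale to the next. The threshold $\gamma=2/3$ corresponds to $s=1$.

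To start this argument we need Lipschitz level sets. We obtain them from the quantity $a|u|-\partial_eu$ used in [SUW]. Since $W$ is not convex for $\gamma<1$, we replace the maximum principle by a stability inequality.

## 2. Preliminaries

The rescaling $r^{-\beta}u(z+rx)$ preserves minimality. The map $u\mapsto-u(-x)$ exchanges the two phases and $\lambda_\pm$, so every statement about the positive phase has a counterpart for the negative one. We use two standard facts.

**(R) Regularity** ([GG]; see also [LP]). Minimizers are $C^{1,\sigma}_{\rm loc}$, with interior bounds depending on $\sup|u|$. Here $\sigma=\beta-1$ if $\gamma<1$, and we may take $\sigma=1/2$ if $\gamma\ge1$. In $\{u\neq0\}$ they are smooth and $\Delta u=W'(u)$. Consequently, locally bounded sequences of minimizers subconverge in $C^1_{\rm loc}$ to minimizers.

**(N) Nondegeneracy.** Let $v\ge0$ be continuous, with $\Delta v\ge c_*v^{\gamma-1}$ in $\{v>0\}$ (classically if $\gamma\le1$, weakly if $\gamma>1$). If $z\in\overline{\{v>0\}}$, then $\max_{\overline B_r(z)}v\ge c\,r^\beta$, where $c=c(c_*,n,\gamma)$.

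To prove (N) we may assume $v(z)>0$. For $\gamma\le1$, the function $v^{2-\gamma}-c|x-z|^2$ is subharmonic in $\{v>0\}$ for small $c$. For $\gamma>1$, compare $v$ with the supersolution $c|x-z|^\beta$. In particular, (N) applies to $u^+$ and $u^-$.

On $(0,1/2]$ the function $\kappa$ is increasing and bounded, and $\kappa(\ell)\le C\kappa(\ell/2)$. Set
$$\Phi(\ell)=\int_\ell^{1/2}\frac{dt}{t\,\kappa(t)}.$$
For $\ell\le1/4$,
$$\Phi(\ell)\asymp\begin{cases}\log(1/\ell),&s<1,\\ \log^2(1/\ell),&s=1,\\ \ell^{1-s},&s>1.\end{cases}\tag{2.1}$$
Note that $\frac1{s-1}=\frac{2-\gamma}{3\gamma-2}$.

## 3. A stability inequality

We use the generator of special conformal transformations,
$$Zu=X\cdot\nabla u-(n-2)x_nu,\qquad X=|x|^2e_n-2x_nx .$$
Since $\partial_iX_j+\partial_jX_i=-4x_n\delta_{ij}$ and $\Delta X=2(n-2)e_n$, every $C^3$ function satisfies
$$\Delta Zu=X\cdot\nabla\Delta u-(n+2)x_n\Delta u.\tag{3.1}$$

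**Lemma 3.1.** *There is a universal $c_0>0$ with the following property. Let $u$ be a minimizer near the closure of a bounded convex domain $D$. Let $a>0$, $\xi\in\mathbb R^n$ and $\tau\in\mathbb R$ satisfy $2n|\tau x_n|\le c_0a$ in $D$, and set*
$$h=a|u|+\xi\cdot\nabla u+\tau Zu .$$
*Then, for all $\zeta\in C_c^\infty(D)$,*
$$c_0a\int_{\{u\ne0\}}\zeta^2\,|W'(u)|\,h^+\le\int (h^+)^2|\nabla\zeta|^2.\tag{3.2}$$
*If $\gamma>1$, then also $\Delta h^+\ge c(a)(h^+)^{\gamma-1}$ weakly in $D$, with $c(a)>0$.*

Note that $h$ is continuous and vanishes a.e. on $\{u=0\}$.

*Proof.* **Step 1: smoothing the potential.** For $k\ge1$ define $\delta_\pm>0$ by $\lambda_\pm\delta_\pm^{\gamma-2}=k$. The ratio $\delta_+/\delta_-$ does not depend on $k$. Put
$$W_k(t)=\lambda_\pm\big((t^2+\delta_\pm^2)^{\gamma/2}-\delta_\pm^\gamma\big)\ \text{ for }\pm t\ge0,\qquad \nu_k=\tfrac14\min\{\delta_+,\delta_-\}.$$
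Then $W_k\in C^3(\mathbb R)$. Moreover $W_k\to W$ locally uniformly, and smoothly away from $0$. With $m=(2-\gamma)t^2/(t^2+\delta_\pm^2)\in[0,2)$ we have $tW_k''=(1-m)W_k'$, so $|tW_k''|\le|W_k'|$. We claim that
$$|W_k'(t)|-(|t|-\nu_k)W_k''(t)\ge2c_0|W_k'(t)|.\tag{3.3}$$
This is clear at $t=0$. Otherwise the left side equals $|W_k'|\,\big[m+\frac{\nu_k}{|t|}(1-m)\big]$. If $|t|\le\delta_\pm/2$, then $m\le2/5$ and $\nu_k/|t|\ge c$, so the bracket is bounded below. If $|t|\ge\delta_\pm/2$, then $\nu_k/|t|\le1/2$, and the bracket is at least $m/2\ge(2-\gamma)/10$. This proves (3.3).

**Step 2: approximating $u$.** Let $u_k$ minimize
$$\int_D\tfrac12|\nabla v|^2+W_k(v)+(v-u)^4$$
over $u+H_0^1(D)$. By truncation, $|u_k|\le\sup_D|u|$. Comparing with $u$, and then using the minimality of $u$, gives
$$J(u_k)+\int_D(u_k-u)^4\le J(u)+o(1)\le J(u_k)+o(1).$$
So $u_k\to u$ in $L^4$ and $J(u_k)\to J(u)$. Hence $u_k\to u$ strongly in $H^1(D)$. Along a subsequence, $u_k$ and $\nabla u_k$ converge a.e.

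We have $\Delta u_k=W_k'(u_k)+f_k$, where $f_k=4(u_k-u)^3\to0$ in $H^1(D)$. By (R) and Schauder theory, $u_k\in C^3(D)$. The second variation gives, for Lipschitz $\phi$ with compact support,
$$Q_k(\phi):=\int|\nabla\phi|^2+W_k''(u_k)\phi^2\ge-12\int(u_k-u)^2\phi^2.\tag{3.4}$$

**Step 3: testing.** Let $L_k=\Delta-W_k''(u_k)$ and
$$h_k=a(|u_k|-\nu_k)+\xi\cdot\nabla u_k+\tau Zu_k .$$
Then $h_k\to h$ in $L^2$ and a.e. Up to errors bounded by $C(|f_k|+|\nabla f_k|)$, we have:

- $L_k(|u_k|-\nu_k)\ge2c_0|W_k'(u_k)|$, by Kato's inequality and (3.3);
- $L_k(\xi\cdot\nabla u_k)=0$;
- $L_kZu_k=x_n\big[(n-2)u_kW_k''(u_k)-(n+2)W_k'(u_k)\big]$, by (3.1).

The last expression is at most $2n|x_n||W_k'(u_k)|$ in absolute value. Therefore, weakly,
$$L_kh_k\ge c_0a|W_k'(u_k)|-\epsilon_k,\qquad 0\le\epsilon_k\to0\text{ in }L^2(D).\tag{3.5}$$
Testing with $\zeta^2h_k^+$ gives
$$\int\big(c_0a|W_k'(u_k)|-\epsilon_k\big)\zeta^2h_k^+\le\int(h_k^+)^2|\nabla\zeta|^2-Q_k(\zeta h_k^+).$$
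The functions $(u_k-u)^2$ are bounded and tend to $0$ a.e., and $h_k^2$ converges in $L^1$. So (3.4) gives $\liminf Q_k(\zeta h_k^+)\ge0$. Fatou's lemma now yields (3.2).

If $\gamma>1$, then $W_k''\ge0$. Kato's inequality applied to (3.5), followed by Fatou's lemma, gives
$$\Delta h^+\ge c(a)\,\chi_{\{h>0,\ u\ne0\}}\big(|u|^{\gamma-2}h+|u|^{\gamma-1}\big).$$
Considering the cases $|u|\le h$ and $|u|>h$, we see that the right side is at least $c(a)(h^+)^{\gamma-1}$ a.e. ∎

**Proposition 3.2.** *For every $\ell\in(0,1]$ there is $\varepsilon>0$ with the following property. If a minimizer $u$ in $B_2$ is uniformly $\varepsilon$-close to a flat solution with direction $e_n$, then*
$$\tfrac14|u|+\ell^{-1}|\nabla'u|\le u_n\quad\text{in }B_1 .$$

*Proof.* For a unit vector $e\perp e_n$ let $h=\frac14|u|+\ell^{-1}\partial_eu-u_n$. For the flat solution this expression is nonpositive in $B_2$. By (R), $\|h\|_{C^\sigma(B_{3/2})}\le C(\ell)$, and $\sup_{B_{3/2}}h^+\to0$ as $\varepsilon\to0$. We apply Lemma 3.1 with $\tau=0$.

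If $\gamma>1$, then (N) applied to $h^+$ shows that $h^+=0$ in $B_1$ for small $\varepsilon$.

If $\gamma\le1$, then $|W'(u)|\ge c$ on $\{u\ne0\}$. Let $\mathcal I(r)=\int_{B_r}h^+$, which we may assume is at most $1$, and let $r+2\rho\le3/2$. By (3.2),
$$\mathcal I(r)\le C\rho^{-2}\,\mathcal I(r+\rho)\sup_{B_{r+\rho}}h^+ .$$
For $0<t\le\rho$, Hölder continuity gives $\sup_{B_{r+\rho}}h^+\le Ct^\sigma+Ct^{-n}\mathcal I(r+2\rho)$. Choosing $t=\rho\,\mathcal I(r+2\rho)^{1/(n+\sigma)}$, we obtain
$$\mathcal I(r)\le C(\ell)\,\rho^{-n-2}\,\mathcal I(r+2\rho)^{1+\frac{\sigma}{n+\sigma}}.$$
De Giorgi's iteration on the radii $1+2^{-j}$ gives $\mathcal I(1)=0$ once $\mathcal I(3/2)$ is small. ∎

## 4. Graphical minimizers

We say that the positive phase is *$\ell$-graphical* in a ball $B$ if
$$u_n>0\quad\text{and}\quad|\nabla'u|\le\ell u_n\qquad\text{in }B\cap\{u>0\}.$$
Then $u^+$ is nondecreasing in every direction $\xi$ with $\xi_n\ge\ell|\xi'|$. If $\Gamma^+$ meets $B$, it follows that $\{u>0\}=\{x_n>g^+(x')\}$ in $B$ for an $\ell$-Lipschitz function $g^+$. We use the same terminology for the negative phase.

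Throughout this section $u$ is a minimizer in $B_{20}$ and $0<\ell\le\ell_0$, where $\ell_0$ is small and universal. We consider the hypotheses

> $(G^\pm)$: the phase $\{\pm u>0\}$ is $\ell$-graphical in $B_{20}$, and $|g^\pm(0)|\le\ell$.

On such a phase put
$$\psi=\nabla'u/u_n,\qquad d=|x_n-g^\pm(x')|.$$
The level sets of $u$ are graphs with gradient $-\psi$. A *slope function* is a function of the form $v=\partial_\xi u/u_n=\xi_n+\xi'\cdot\psi$, with $\xi\in\mathbb R^n$ constant. Both $\partial_\xi u$ and $u_n$ solve $\Delta f=W''(u)f$, so slope functions solve
$$\mathcal Lv:=\Delta v+b\cdot\nabla v=0,\qquad b=2\nabla u_n/u_n .$$

**Lemma 4.1.** *Assume $(G^+)$, and let $w=U^{-1}(u)$. The following hold in $B_5\cap\{u>0\}$.*

1. *$c\,u/d\le u_n\le C\,u/d$.*
2. *If a slope function $v$ is nonnegative in the positive phase, then $|\nabla v|\le Cv/d$.*
3. *$b=q\,e_n+O(\ell/d)$, where $q=\dfrac{s}{w\,w_n}$, and $|\nabla'q|\le C\ell/d^2$.*
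4. *$w_n\ge1-C\ell$, and hence $q\le(s+C\ell)/d$.*
5. *If $\nabla u(x',g^+(x'))=0$, then $|w_n-1|\le C\ell$ on the vertical line above that point.*

*Proof.* Let $x\in B_{10}$ lie in the positive phase, and let $z=(x',g^+(x'))$. Monotonicity and (N) give
$$u(x)\ge\sup_{B_{d/2}(z)}u\ge c\,d^\beta .$$
So $|W''(u)|+W'(u)/u\le C/d^2$. Harnack's inequality and interior gradient estimates on balls of radius $d/4$ then give $|\nabla u|\le Cu/d$ and $|\nabla u_n|\le Cu_n/d$ in $B_7$. In particular $|b|\le C/d$, and (2) follows in the same way.

The function $u^+$ is subharmonic and vanishes on a cone with vertex $z$. Hence, for a universal $\rho>0$,
$$u(z+\rho d\,e_n)\le\tfrac12\sup_{B_{d/2}(z)}u\le\tfrac12u(x).$$
On the segment from $z+\rho d\,e_n$ to $x$ we have $u_n\le Cu_n(x)$. So $u(x)\le Cd\,u_n(x)$, which completes (1).

Applying (2) to $\ell+\psi_i$ gives $|\nabla\psi|\le C\ell/d$. Differentiating $\nabla'u=u_n\psi$, we find
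$$|\nabla'u_n|+|\Delta'u|\le C\ell\,u_n/d.\tag{4.1}$$
Since $u_{nn}=W'(u)-\Delta'u$, we get $b=qe_n+O(\ell/d)$ with
$$q=\frac{2W'(u)}{u_n}=\frac{2U''(w)}{U'(w)w_n}=\frac{s}{w\,w_n}.$$
By (1), $q\le C/d$. Also $\nabla'q=q\big((\gamma-1)\nabla'u/u-\nabla'u_n/u_n\big)$. This proves (3).

Now let
$$\mu=u_n^2-2W(u)=2W(u)\,(w_n^2-1).$$
This function is continuous, and $\mu\ge0$ on $\Gamma^+$. We have $\partial_n\mu=-2u_n\Delta'u$. Parametrize a vertical line by the value of $u$. Then (4.1) and (1) give
$$\Big|\frac{d\mu}{du}\Big|\le C_*\ell\,\frac{2W(u)+\mu}{u},\tag{4.2}$$
with $C_*$ universal. On a maximal interval where $\mu<0$, integrate from the lower endpoint, where $\mu=0$. This gives $-\mu\le C\ell\,W(u)$. So $w_n\ge1-C\ell$ and $w\ge(1-C\ell)d$, which proves (4).

In the situation of (5), (R) and $d\le Cu^{1/\beta}$ give $\mu=O(u^{2\sigma/\beta}+u^\gamma)$ as $u\to0$. If $\ell_0$ is small, it follows that $u^{-C_*\ell}|\mu|\to0$. By (4.2), the derivative of $u^{-C_*\ell}|\mu|$ is at most $C\ell\,u^{\gamma-1-C_*\ell}$. Hence $|\mu|\le C\ell\,W(u)$, which is (5). ∎

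The next lemma carries a lower bound from the interior of the phases up to the free boundaries. Let $R_\eta=\{|x'|\le1,\ |x_n|\le\eta\}$. Its *faces* are the two discs where $x_n=\pm\eta$.

**Lemma 4.2.** *Assume $(G^+)$ and $(G^-)$, and let $10\ell\le\eta\le1/2$. Let $v$ be a slope function with $v\ge0$ in $R_\eta\cap\{u\ne0\}$ and $v\ge m\ge0$ on both faces. Then, with $C_1$ universal,*
$$v\ge(1-C_1\eta^2)\,m\quad\text{in }B_\eta\cap\{u\ne0\}.$$
*If $\Gamma^+\cap\Gamma^-\cap R_\eta=\emptyset$, the same holds for the positive phase alone, assuming only $(G^+)$ and using only the upper face.*

*Proof.* We may assume $m=1$. Write $v=\partial_\xi u/u_n$. In $R_\eta\cap\{u\ne0\}$, Lemma 4.1(1) gives $|u|/u_n\le C\eta$, and therefore $Zu/u_n=|x'|^2+O(\eta^2)$. Let $a=2n\eta/c_0$ and
$$h=a|u|-Zu+(1-K\eta^2)u_n-\partial_\xi u .$$
Then
$$h/u_n=1-K\eta^2-|x'|^2-v+O(\eta^2).$$
For a large universal $K$, this is negative in $\{u\ne0\}$ near $\partial R_\eta$. So $h^+$ has compact support in the interior of $R_\eta$. Taking $\zeta=1$ near this support in (3.2) gives $h\le0$, and the conclusion follows.

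If the closures of the two phases are disjoint in $R_\eta$, multiply $\zeta$ by a smooth function equal to $1$ near $\overline{\{u>0\}}$ and to $0$ near $\overline{\{u<0\}}$. The gradient of this factor is supported where $h=0$, so the same argument applies. ∎

The singular solution of $\mathcal L_0$ enters in the following estimate.

**Lemma 4.3.** *Assume $(G^+)$, and let $v$ be a slope function that is nonnegative in the positive phase. Then*
$$v(e_n/2)\ge c\,\kappa(\ell)\int_{B_1'}v(x',10\ell)\,dx' .$$

*Proof.* Let $\zeta(x')=((4-|x'|^2)^+)^3$, so that $\Delta'\zeta\ge-C\zeta$. For $10\ell\le t\le1$ set
$$m(t)=\int\zeta(x')\,v(x',t)\,dx',\qquad \bar q(t)=\min\{q(te_n),\,s/t\}.$$
For $|x'|\le2$ we have $|d(x',t)-t|\le3\ell$. By Lemma 4.1(3) and (4), $|b(x',t)-\bar q(t)e_n|\le C\ell/t^2$. Multiply $\mathcal Lv=0$ by $\zeta$, integrate in $x'$, and use $|\nabla v|\le Cv/t$. For a universal $K$ we obtain
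$$m''+\bar q\,m'\le K(1+\ell t^{-3})\,m.\tag{4.3}$$

Define
$$H(t)=\int_t^1\tau^{-s}e^{-K\tau}\,d\tau,\qquad E(t)=e^{K\ell/t},\qquad F=HE .$$
Then $H''+\frac stH'=K|H'|\ge KH$. Also $-tH'/H\ge(s-1)^+$, so $\frac st+\frac{2H'}H\le\frac1t$. Since $E'<0$ and $F'<0$,
$$F''+\bar qF'\ \ge\ F''+\tfrac stF'\ \ge\ KF+H\big(E''+\tfrac1tE'\big)\ \ge\ K(1+\ell t^{-3})F .$$
As $F(1)=0$, the maximum principle and (4.3) give $m(t)\ge m(10\ell)F(t)/F(10\ell)$. Finally, $F(10\ell)\le C/\kappa(\ell)$ and $F(1/2)\ge c$, while $m(1/2)\le Cv(e_n/2)$ by Lemma 4.1(2). ∎

**Proposition 4.4.** *Let $c_1=1/480$. There are universal $\eta,c>0$ with the following property. Assume $(G^+)$ with $g^+(0)=0$. Let $v_i=\partial_{\xi_i}u/u_n$ with $|\xi_i|\le2$, $i=1,2$.*

*(a) Assume also $(G^-)$ and $g^-(0)\ge-c_1\ell$. If $v_1,v_2\ge0$ and $v_1+v_2\ge\ell/10$ in $\{u\ne0\}$, then for some $i$,*
$$v_i\ge c\,\ell\,\kappa(\ell)\quad\text{in }B_\eta\cap\{u\ne0\}.$$

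*(b) Assume instead that $\Gamma^+\cap\Gamma^-=\emptyset$. If $v_1,v_2\ge0$ and $v_1+v_2\ge\ell/10$ in $\{u>0\}$, then for some $i$ we have $v_i\ge c\ell$ in $B_\eta\cap\{u>0\}$.*

*Proof.* Fix $\eta\le1/2$ with $C_1\eta^2\le1/2$, and take $\ell_0\le\eta/10$.

(b) One of the $v_i$ is at least $\ell/20$ at $e_n/2$. By Lemma 4.1(2) it is at least $c\ell$ on the upper face of $R_\eta$. Apply Lemma 4.2.

(a) Let $x_n=\phi^\pm(x')$, $|x'|\le1$, be the level sets of $u$ through the points $\pm2c_1\ell e_n$. They are $\ell$-Lipschitz, and $|\phi^\pm|\le2\ell$.

We first check that $d\ge c\ell$ on these level sets. Write $d=d(x',\phi^+(x'))$. Monotonicity and Lemma 4.1(1), integrated along vertical lines, give
$$u(x',10\ell)\le u(11\ell e_n)\le Cu(2c_1\ell e_n)=Cu(x',\phi^+(x'))\le C(d/\ell)^c\,u(x',10\ell).$$
So $d\ge c\ell$. The argument for $\phi^-$ is the same.

Let $v_i^\pm(x')=v_i(x',\phi^\pm(x'))$. Lemma 4.1(2) now gives $v_i^\pm(x')\le Cv_i(x',\pm10\ell)$. By Lemma 4.3,
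$$v_i(\pm e_n/2)\ge c\,\kappa(\ell)\int_{B_1'}v_i^\pm.\tag{4.4}$$

The phases are coupled because their level sets cannot cross. The function $Y=\phi^+-\phi^-$ is positive, and $Y\le6c_1\ell$ on $B'_{c_1}$. Moreover,
$$\xi_1'\cdot\nabla Y=v_1^--v_1^+\ge\frac\ell{10}-v_1^+-v_2^- .$$
For $y\in B'_{c_1}$, integrate this along the segment from $y-\xi_1'/4$ to $y$. We obtain
$$\int_0^{1/4}(v_1^++v_2^-)(y-t\xi_1')\,dt\ge\frac\ell{40}-6c_1\ell=\frac{\ell}{80}.$$
Integrating in $y$ and using (4.4) gives
$$v_1(e_n/2)+v_2(-e_n/2)\ge c\,\ell\,\kappa(\ell).$$
The same holds with the indices exchanged. In addition, $v_1+v_2\ge\ell/10$ at each of the points $\pm e_n/2$. These four inequalities give
$$\min_\pm v_1(\pm e_n/2)+\min_\pm v_2(\pm e_n/2)\ge c\,\ell\,\kappa(\ell).$$
So one of the $v_i$ is at least $c\ell\kappa(\ell)$ at both points. By Lemma 4.1(2), the same holds on both faces of $R_\eta$ with a smaller $c$. Apply Lemma 4.2. ∎

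## 5. Proof of Theorem 1

By Proposition 3.2, both phases are $\ell_0/4$-graphical in $B_1$ if $\varepsilon_0$ is small. By closeness and (N), the free boundaries in $B_1$ lie in $\{|x_n|\le1/100\}$. Also by (N), a phase that is absent from the flat solution is absent from $B_1$. By symmetry it suffices to treat $\Gamma^+$.

Fix $z\in\Gamma^+\cap B_{3/4}$, and let $\delta=\operatorname{dist}(z,\Gamma^-)\in[0,\infty]$. For $r\le1/4$ put
$$N(r)=\operatorname{diam}\psi\big(B_r(z)\cap\{u\ne0\}\big),\qquad N^+(r)=\operatorname{diam}\psi\big(B_r(z)\cap\{u>0\}\big).$$
We claim that, for universal $\theta,c,c_2\in(0,1)$:

1. If $\delta\le c_2rN(r)$, then $N(\theta r)\le\big(1-c\,\kappa(N(r))\big)N(r)$.
2. If $\delta>c_2rN(r)$, then $\Gamma^+\cap\Gamma^-\cap B_{c_2r/4}(z)=\emptyset$.
3. If $\Gamma^+\cap\Gamma^-\cap B_r(z)=\emptyset$, then $N^+(\theta r)\le(1-c)N^+(r)$.

If one of these diameters vanishes, then $N^+$ vanishes at all smaller radii. So we may assume that they are positive.

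Write $N=N(r)$. Let $p$ be a value of $\psi$ in $B_r(z)$, and let $\tilde e=(p,1)/|(p,1)|$. Since $\nabla u=u_n(\psi,1)$, we have $\frac12u_n\le\partial_{\tilde e}u\le2u_n$. Moreover, with $\tilde e$ as the vertical direction, both phases are $\ell$-graphical in $B_r(z)$ for $\ell=2N$.

*Proof of (1).* Rescale $B_r(z)$ to $B_{20}$. In the rotated frame $|g^-(0)|\le40\delta/r$, which is at most $c_1\ell$ if $c_2=c_1/20$. Given a unit vector $e\in\mathbb R^{n-1}$, let $M_e$ and $m_e$ be the supremum and infimum of $e\cdot\psi$ in $B_r(z)\cap\{u\neq0\}$.

Suppose that $M_e-m_e\ge N/2$. Take $\xi_1=M_ee_n-e$ and $\xi_2=e-m_ee_n$. The functions $v_i=\partial_{\xi_i}u/\partial_{\tilde e}u$ are nonnegative, and their sum is at least $N/4\ge\ell/10$. By Proposition 4.4(a), one of $M_e-e\cdot\psi$ and $e\cdot\psi-m_e$ is at least $cN\kappa(N)$ in $B_{\theta r}(z)$, where $\theta=\eta/20$. So the oscillation of $e\cdot\psi$ there is at most $(1-c\kappa(N))N$.

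If $M_e-m_e<N/2$, the same bound is trivial for small $c$. Taking the supremum over $e$ proves (1).

*Proof of (2).* Suppose $y\in\Gamma^+\cap\Gamma^-$ and $|y-z|<c_2r/4$. In the rotated frame both free boundaries are $2N$-Lipschitz graphs through $y$. Hence $\delta\le4N|y-z|\le c_2rN$.

*Proof of (3).* Argue as in (1), using only the positive phase and Proposition 4.4(b).

Now let $r_j=\theta^j/4$. Since $t\kappa(t)$ is increasing, each application of (1) increases $\Phi(N(r_j))$ by at least a universal constant. Since $\kappa$ is bounded, each application of (3) does the same for $\Phi(N^+(r_j))$. Apply (1) as long as its hypothesis holds. If it fails at some scale, then by (2), statement (3) applies at all scales after a universal number of further steps. As $N^+\le N$, we conclude that
$$\Phi(N^+(r))\ge c\log(1/r)-C .$$
By (2.1), $N^+(r)\le C\omega_\alpha(r)$ for a universal $\alpha$.

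Thus $\psi$ extends continuously from $\{u>0\}$ to $\Gamma^+\cap B_{3/4}$, and its trace has modulus $C\omega_\alpha$. As $t\downarrow0$, the level sets $\{u=t\}$ are graphs with gradient $-\psi$ that converge to the graph of $g^+$. So $g^+\in C^1$ and $\nabla g^+(x')=-\psi(x',g^+(x'))$. ∎

## 6. Proof of Theorem 2

In this section $0<\gamma<1$, so $1<\beta<2$ and $0<s<2$. Planar cones were studied in [LP]. We include a short proof of the classification that we need.

**Lemma 6.1.** *Every nonzero $\beta$-homogeneous minimizer in $\mathbb R^2$ is flat.*

*Proof.* Write $u=r^\beta f(\vartheta)$, with $f\in C^1$. If $f$ has no zeros, then $W''(u)\le-c/r^2$. The second variation would give $\int|\nabla\phi|^2\ge c\int\phi^2/r^2$ for all $\phi\in C_c^\infty(\mathbb R^2\setminus\{0\})$, which is false.

So $f$ has zeros. On each arc of $\{f\ne0\}$ the quantity $\mu=f'^2+\beta^2f^2-2W(f)$ is constant. It equals $f'^2\ge0$ at the endpoints. Write $|w|=rk(\vartheta)$. Since $|\nabla w|^2-1=\mu/(2W(f))$, equation (1.1) shows that $k''+k$ has the sign of $-\mu$.

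Suppose $\mu>0$ on an arc $(0,L)$. From $|f|''+\beta^2|f|>0$ we get $\int_0^L f'^2<\beta^2\int_0^L f^2$, so $L>\pi/\beta>\pi/2$. Also $L<\pi$. Otherwise $k'\sin\vartheta-k\cos\vartheta$ would be strictly decreasing on $(0,\pi)$, with limits $0$ and $k(\pi)\ge0$ at the two ends. Here we used that $k'=O(t^{1/\beta-1})$ at distance $t$ from an endpoint of the arc.

Since $f'\ne0$ at the endpoints, the adjacent arcs have the same $\mu$, and $f$ has the opposite sign on them. So the circle is divided into an even number of arcs with lengths in $(\pi/2,\pi)$. This is impossible.

Hence $\mu=0$ on every arc. Each arc is then a half circle on which $w=x\cdot e$. So $u$ is flat, or $u=U(\pm|x\cdot e|)$. It remains to show that $U(|t|)$ is not minimizing on $[-1,1]$; the other sign is symmetric.

For $m=U(a)$, $0<a<1$, let
$$T=\int_m^{U(1)}\frac{dv}{\sqrt{2W(v)-2W(m)}}=1+a\Big[\int_1^{1/a}\big((1-y^{-s})^{-1/2}-1\big)dy-1\Big].$$
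The last integral, taken over $(1,\infty)$, equals $1$ for $s=2$ and is larger for $s<2$. So $T>1$ for small $a$, while $T\to0$ as $a\to1$. Let $m_*>0$ be the first value at which $T=1$. The even solution of $v''=W'(v)$ with $v(0)=m_*$ then satisfies $v(\pm1)=U(1)$. Its energy is $2E(m_*)$, where
$$E(m)=W(m)+\int_m^{U(1)}\sqrt{2W(v)-2W(m)}\,dv .$$
The energy of $U(|t|)$ is $2E(0)$. Since $E'(m)=W'(m)(1-T)<0$ on $(0,m_*)$, the function $U(|t|)$ is not minimizing. ∎

We now prove the theorem. Near a free boundary point where $\nabla u\ne0$, the set $\Gamma^+=\Gamma^-$ is a $C^{1,\beta-1}$ hypersurface. We decrease $\alpha$ so that $\alpha\le\beta-1$.

At a free boundary point $z$ with $\nabla u(z)=0$, (R) gives $|u(x)|\le C|x-z|^\beta$. So the rescalings $r^{-\beta}u(z+rx)$ subconverge to global minimizers, which are nonzero by (N). Weiss's monotonicity formula [W, LP] states that
$$r^{-n-s}J(u,B_r(z))-\frac\beta2\,r^{-n-s-1}\int_{\partial B_r(z)}u^2$$
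is nondecreasing in $r$, and is constant only if $u$ is $\beta$-homogeneous about $z$. Hence these blow-ups are $\beta$-homogeneous.

Let $\Sigma(u)$ be the set of free boundary points with $\nabla u=0$ at which no blow-up is flat. Theorem 1 gives the asserted regularity away from $\Sigma(u)$.

We claim that if $u_k\to u$ locally uniformly and $\Sigma(u_k)\ni z_k\to z$, then $z\in\Sigma(u)$. By (R) and (N), $z$ is a free boundary point of $u$ with $\nabla u(z)=0$. Suppose $u$ has a flat blow-up at $z$. Then Theorem 1 applies to $u_k$ in a fixed ball around $z$, for large $k$. By its proof, $\nabla u_k/|\nabla u_k|$ has a limit at $z_k$ from each phase adjacent to $z_k$. If both phases are adjacent, the two limits agree, because $g^+-g^-\ge0$ vanishes there.

Call this limit $e$. Every blow-up of $u_k$ at $z_k$ is then a nonzero, nondecreasing, $\beta$-homogeneous function of $x\cdot e$. By the equation it is flat. This contradicts $z_k\in\Sigma(u_k)$ and proves the claim. In particular, $\Sigma(u)$ is relatively closed.

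We have compactness, homogeneity of blow-ups, and upper semicontinuity of $\Sigma$. So Federer's dimension reduction [S, Appendix A] applies. If the stated bounds on $\Sigma$ failed, it would produce a nonzero, non-flat, homogeneous minimizer that is invariant in $n-2$ directions. By the usual cutoff argument on long cylinders, its planar profile is a minimizer. This contradicts Lemma 6.1. ∎

## 7. Proof of Theorem 3

A planar minimizer remains a minimizer when it is extended trivially to $\mathbb R^n$. So we take $n=2$, and $\psi=u_1/u_2$ is scalar. Now $s\ge1$, so $\kappa(\ell)\to0$ as $\ell\to0$.

**Lemma 7.1.** *A bounded solution of $\mathcal L_0\varphi=0$ in $\{0<x_2<T\}$, continuous up to $x_2=T$, satisfies $\sup|\varphi|=\sup_{\{x_2=T\}}|\varphi|$. A bounded solution in $\{x_2>0\}$ is constant.*

*Proof.* The function $\int_{x_2}^T\tau^{-s}d\tau+x_1^2+T^2-x_2^2$ is a nonnegative supersolution. It tends to infinity as $x_2\to0$ or $|x_1|\to\infty$. This gives the first statement.

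For a bounded solution in the half-plane, $|\nabla\varphi|\le C/x_2$. Apply the first statement to $\varphi(x+te_1)-\varphi(x)$ and let $T\to\infty$. Then $\varphi$ depends only on $x_2$, so $\varphi'=cx_2^{-s}$. Boundedness forces $c=0$. ∎

The next lemma says that each phase keeps its own direction for about $1/\kappa(\ell)$ dyadic scales.

**Lemma 7.2.** *For every $\eta\in(0,1/10)$ there are $\theta\in(0,1/20)$ and $c_\eta,\ell_\eta>0$ with the following property. Suppose that both phases of a minimizer are $\ell$-graphical in $B_1$, with $\ell\le\ell_\eta$, and that $0$ is a branch point. Then*
$$|\psi(x)-\psi(\pm\theta e_2)|\le\eta\ell\qquad\text{if }\ \pm x_2\ge\tfrac\eta2|x|\ \text{ and }\ e^{-c_\eta/\kappa(\ell)}\le|x|\le\theta .$$

*Proof.* We treat the positive phase. Let $y=x_2/|x|$. By Lemma 4.1(5), $q(x_2e_2)=(s+O(\ell))/x_2$. By Lemma 4.1(3), for $|x|\le1/4$,
$$\Big|b-\frac s{x_2}e_2\Big|\le\frac{C_0\ell}{y^2|x|}\qquad\text{in the sector }\{y\ge10\ell\}.\tag{7.1}$$
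This estimate is invariant under dilations.

**Step 1.** Given $\eta'>0$, there is $\theta<1/20$ such that, for all small $\ell$,
$$|\psi-\psi(\theta e_2)|\le\eta\ell/3\quad\text{on }\{|x|=\theta,\ y\ge\eta'\}.\tag{7.2}$$
Otherwise there are counterexamples with $\theta_k,\ell_k\to0$. By (7.1), the functions $\psi_k(\theta_kx)/\ell_k$ subconverge locally uniformly in $\{x_2>0\}$ to a bounded solution of $\mathcal L_0\varphi=0$. This solution is nonconstant, contradicting Lemma 7.1.

**Step 2: two supersolutions.** Rescale $B_\theta$ to $B_1$. For $10\ell\le y\le1$ and $0<|x|\le1$ define
$$G(y)=\int_y^1\tau^{-s}e^{K(\tau-\ell/\tau)}\,d\tau,$$
$$F_0=G(y)+A\log\frac1{|x|},\qquad F_1=|x|\,G(y)+A(1-|x|).$$
Here $K=4(C_0+s+2)$, and $A$ is chosen below. We have $|G'|\asymp y^{-s}$ and
$$G''+\frac syG'=-K(1+\ell y^{-2})|G'|.$$
Let $\mathcal AG=(1-y^2)(G''+\frac syG')-yG'$. In polar coordinates,
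$$|x|^2\mathcal L_0F_0=\mathcal AG-sA,\qquad |x|\,\mathcal L_0F_1=\mathcal AG+(1+s)(G-A).$$
Using (7.1), we get for $j=0,1$
$$\begin{aligned}|x|^{2-j}\mathcal LF_j\le{}&-K(1-y^2)(1+\ell y^{-2})|G'|+|G'|+(1+s)G-sA\\&+C_0\ell y^{-2}\big(|G'|+G+A\big).\end{aligned}$$

Choose a universal $y_0\le1/2$ such that $G\le|G'|$ for $y\le y_0$. For $y\ge y_0$ the right side is at most $C-sA+C\ell(1+A)$. This is negative for a large universal $A$ and small $\ell$.

For $y\le y_0$, the choice of $K$ bounds the right side by $\ell y^{-2}(C_0A-|G'|)-sA$. The first term is positive only when $y\ge c$, so the sum is again negative for small $\ell$. Thus $\mathcal LF_j\le0$.

**Step 3: comparison.** We claim that, in the rescaled sector $\{y>10\ell,\ |x|<1\}$,
$$|\psi-\psi(e_2)|\le\frac{\eta\ell}3+\frac{2\ell F_1}{G(\eta')}+\frac{2\ell F_0}{G(10\ell)}.$$
The left side is at most $2\ell$. On the circular part of the boundary the inequality holds by (7.2) where $y\ge\eta'$, and because $F_1\ge G(\eta')$ where $y\le\eta'$. On the straight sides $F_0\ge G(10\ell)$, and $F_0\to\infty$ at the vertex. The maximum principle proves the claim.

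For $y\ge\eta/2$ we have $F_1\le C(\eta)$ and $F_0\le C(\eta)+A\log(1/|x|)$. Also $G(\eta')\ge c/\kappa(\eta')$ and $G(10\ell)\ge c/\kappa(\ell)$. Choose $\eta'$ so that the second term is at most $\eta\ell/3$; this fixes $\theta$. Then choose $c_\eta$ and $\ell_\eta$ so that the third term is at most $\eta\ell/3$ whenever $\log(1/|x|)\le c_\eta/\kappa(\ell)$. Scaling back proves the lemma. ∎

### The example

Let $u$ minimize $J$ on the cylinder $S=(\mathbb R/2\pi\mathbb Z)\times(-1,1)$, with
$$u(x_1,\pm1)=U\big(\pm(1+\varepsilon\sin x_1)\big).$$
It is a minimizer in every disc contained in the strip. We take $\varepsilon$ small.

**Step 1: flatness.** We use the calibration from [DS2, §3.1]:
$$J(f,S)=\frac12\int_S\big|\nabla f-\sqrt{2W(f)}\,e_2\big|^2+\int_S\sqrt{2W(f)}\,\partial_2f .$$
The last term depends only on the boundary values of $f$. Let $V=U(x_2+\varepsilon)$, so that $u\le V$ on $\partial S$. Since $J(\min\{u,V\})\ge J(u)$, the function $f=\max\{u,V\}$ satisfies $J(f)\le J(V)$. Hence $\nabla f=\sqrt{2W(f)}\,e_2$. Integrating this equation from the two boundary circles gives $f=V$. Together with the symmetric argument, this yields
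$$U(x_2-\varepsilon)\le u\le U(x_2+\varepsilon).$$

**Step 2: linearization.** The functions $(w-x_2)/\varepsilon$ are bounded by $1$. By (1.1) and Schauder estimates, they subconverge in $C^2_{\rm loc}(\{0<|x_2|\le1\})$, as $\varepsilon\to0$, to a solution of $\mathcal L_0\varphi=0$. By Lemma 7.1 the limit is
$$\varphi=\pm I(|x_2|)\sin x_1\qquad\text{for }\pm x_2>0 .$$
Here $I$ is the even power series solution of $I''+\frac stI'=I$ with $I(1)=1$. Its coefficients are positive, so $0<I(0)\le I\le1$ on $[0,1]$. In particular,
$$\psi/\varepsilon\to\pm I(|x_2|)\cos x_1\qquad\text{locally uniformly in }\{0<\pm x_2\le1\}.\tag{7.3}$$

**Step 3: $|\psi|\le2\varepsilon$.** By Proposition 3.2 and Step 2, $u_2>0$ in $\{u\ne0\}$, and $\ell:=\sup|\psi|\to0$ as $\varepsilon\to0$. Dilate any unit disc centered on $\{x_2=0\}$ by the factor $20$. Then $(G^\pm)$ hold with parameter $\max\{\ell,20\varepsilon\}$.

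Suppose that $\ell>2\varepsilon$. Apply Lemma 4.2 to $\ell\pm\psi$, with a fixed $\eta$ satisfying $C_1\eta^2\le1/2$. By (7.3) we may take $m=\ell-2\varepsilon$. This gives $|\psi|\le\ell/2+\varepsilon$ in $\{|x_2|<\eta/20\}$. Elsewhere $|\psi|\le2\varepsilon$ by (7.3). Both bounds are less than $\ell$, a contradiction.

**Step 4: a branch point.** Fix a small universal $t>0$. By Step 2,
$$w(x_1,t)-w(x_1,-t)=2t+2\varepsilon I(t)\sin x_1+o(\varepsilon).$$
Let $g=g^+-g^-\ge0$. By Lemma 4.1(4), the left side is at least $(1-C\varepsilon)(2t-g(x_1))$. So $g(-\pi/4)>0$.

If $g(x_1)>0$, then $u_2$, and hence $\nabla u$, vanishes at both points $(x_1,g^\pm(x_1))$. By Lemma 4.1(5), the left side is then at most $(1+C\varepsilon)2t$. So $g(\pi/4)=0$.

Let $z_1$ be the first zero of $g$ in $(-\pi/4,\pi/4]$. By continuity of $\nabla u$, the point $z=(z_1,g^+(z_1))$ is a branch point.

By Theorem 1, the two phases have a common normal at $z$. Move $z$ to the origin and rotate, by an angle of at most $2\varepsilon$, so that this normal is $e_2$. The rotation changes the values of $\psi$ by a constant plus $O(\varepsilon^2)$. In the new coordinates,
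$$|\psi|\le5\varepsilon\ \text{ in }B_{1/2},\qquad \psi(x)\to0\ \text{ as }x\to0 .$$
Since $2\cos z_1\ge\sqrt2$, (7.3) gives, for each fixed $t\in(0,1/2)$ and all sufficiently small $\varepsilon$,
$$\psi(te_2)-\psi(-te_2)\ge I(0)\,\varepsilon.\tag{7.4}$$

**Step 5: the angle between the phases decays slowly.** Let $M=5/I(0)\ge5$. Fix $\eta$ small, depending only on $M$ and universal constants. Take $\theta$ and $c_\eta$ from Lemma 7.2, and then take $\varepsilon$ small. Starting from $r_1=1/2$, define
$$p_j^\pm=\psi(\pm\theta r_je_2),\qquad D_j=p_j^+-p_j^-,\qquad \ell_j=MD_j,$$
$$\rho_j=e^{-c_\eta/\kappa(\ell_j)},\qquad r_{j+1}=\sqrt{\rho_j}\,r_j .$$
Since $\ell_j\le10M\varepsilon$, all the $\ell_j$ and $\rho_j$ are as small as we wish. We prove by induction that
$$D_j>0\qquad\text{and}\qquad|\psi|\le\ell_j\ \text{ in }B_{r_j}.\tag{7.5}$$

For $j=1$ this follows from (7.4). Assume (7.5) for some $j$. Lemma 7.2 gives
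$$|\psi-p_j^\pm|\le\eta\ell_j\quad\text{on }\Big\{\pm x_2\ge\tfrac\eta2|x|,\ \ \rho_jr_j\le|x|\le\theta r_j\Big\}.\tag{7.6}$$
In particular,
$$D_{j+1}\ge D_j-2\eta\ell_j\ge D_j/2 .$$
The faces of the rectangle $(r_{j+1}/\eta)R_\eta$ lie in the regions in (7.6). Lemma 4.2, applied to $\ell_j\pm\psi$, therefore gives
$$p_j^--(\eta+2C_1\eta^2)\ell_j\le\psi\le p_j^++(\eta+2C_1\eta^2)\ell_j\quad\text{in }B_{r_{j+1}}.$$
So the oscillation of $\psi$ in $B_{r_{j+1}}$ is at most $2D_j$. As $\psi\to0$ at the origin, we get $|\psi|\le2D_j\le4D_{j+1}\le\ell_{j+1}$ there. This proves (7.5).

Since $\ell_{j+1}\ge\ell_j/2$,
$$\Phi(\ell_{j+1})-\Phi(\ell_j)\le\frac C{\kappa(\ell_j)}\le C\log\frac{r_j}{r_{j+1}} .$$
Summing and using (2.1), we find $c,\alpha'>0$ such that
$$D_j\ge c\,\omega_{\alpha'}(r_j)\qquad\text{for all }j.\tag{7.7}$$

**Step 6: the gap.** Given a small $r$, choose $j$ with $\theta r_{j+1}/2\le r\le\theta r_j/2$. Let $x_2=\phi^\pm(x_1)$ be the level curves of $u$ through $\pm\eta re_2$. For $|x_1|\le r$ they lie in the regions in (7.6). Hence $(\phi^+-\phi^-)'\le-D_j/2$, and
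$$(\phi^+-\phi^-)(-r)\ge2\eta r+\tfrac12D_jr .$$
By Lemma 4.1(5) on the line $x_1=0$, the values of $|w|$ on these curves are at most $(1+C\ell_j)\eta r$. By Lemma 4.1(4) on the line $x_1=-r$, it follows that
$$|\phi^\pm(-r)-g^\pm(-r)|\le(1+C\ell_j)\eta r .$$
Here $C$ is universal, so we may assume that $\eta$ was chosen with $2CM\eta\le1/4$. Using (7.7) and $r\le r_j$, we conclude that
$$g^+(-r)-g^-(-r)\ge\tfrac12D_jr-2C\eta\ell_jr\ge\tfrac14D_jr\ge c\,r\,\omega_{\alpha'}(r).$$
Finally, rescaling $B_{1/2}$ to $B_2$ gives a minimizer that is $C\varepsilon$-close to $U(x_2)$ and satisfies the same lower bound with a smaller $c$. ∎

## References

[AU] Y. Alamri, J. M. Urbano, *The two-phase Alt–Phillips problem for quasilinear operators*, arXiv:2604.05245.

[AP] H. W. Alt, D. Phillips, *A free boundary problem for semilinear elliptic equations*, J. Reine Angew. Math. 368 (1986).

[DSV] G. De Philippis, L. Spolaor, B. Velichkov, *Regularity of the free boundary for the two-phase Bernoulli problem*, Invent. Math. 225 (2021).

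[DS1] D. De Silva, O. Savin, *On certain degenerate one-phase free boundary problems*, SIAM J. Math. Anal. 53 (2021).

[DS2] D. De Silva, O. Savin, *The Alt–Phillips functional for negative powers*, Bull. Lond. Math. Soc. 55 (2023).

[FR] X. Fernández-Real, *Classification of blow-ups for the Alt–Phillips problem in three dimensions*, arXiv:2606.00538.

[FS] M. Fotouhi, H. Shahgholian, *A semilinear PDE with free boundary*, Nonlinear Anal. 151 (2017).

[GG] M. Giaquinta, E. Giusti, *Sharp estimates for the derivatives of local minima of variational integrals*, Boll. Un. Mat. Ital. A (6) 3 (1984).

[LP] E. Lindgren, A. Petrosyan, *Regularity of the free boundary in a two-phase semilinear problem in two dimensions*, Indiana Univ. Math. J. 57 (2008).

[SY1] O. Savin, H. Yu, *Stable and minimizing cones in the Alt–Phillips problem*, preprint (2025).

[SY2] O. Savin, H. Yu, *Free boundary regularity in the triple membrane problem*, Ars Inven. Anal. (2021).

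[SUW] H. Shahgholian, N. Uraltseva, G. S. Weiss, *The two-phase membrane problem – regularity of the free boundaries in higher dimensions*, Int. Math. Res. Not. (2007).

[S] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

[W] G. S. Weiss, *Partial regularity for weak solutions of an elliptic free boundary problem*, Comm. Partial Differential Equations 23 (1998).
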